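\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=0.90in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Lev}{\mathcal L}
\newcommand{\bn}{\mathbf n}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Schatten classes and finite type]
{Schatten classes, finite type, and boundary varieties of pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
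We prove that the spectrum of the $\db$-Neumann Laplacian detects finite
type in every dimension and every degree. On a bounded pseudoconvex
domain in $\C^n$ with smooth boundary, the $\db$-Neumann operator $N_q$
belongs to some Schatten class if and only if the boundary has finite
$q$-type. Fu proved this for $q=n-1$. The Hankel operators with conjugate
linear symbols detect finite D'Angelo type in the same way. We also
determine how strongly a boundary variety obstructs compactness. A
$q$-dimensional variety forces the $k$th min--max value on $(0,q)$-forms
to be $O(\log k)$. For $q\le n-2$, every rate $o(\log k)$ can be exceeded.
In particular, $N_1$ can be compact on a smooth pseudoconvex domain in
$\C^3$ whose boundary contains an analytic disc. The proofs use kernel
synthesis on rescaled cells and local Taylor approximation of a weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
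\tableofcontents

\section{Introduction}

\subsection{Background and the problem}

For an operator $T$ between Hilbert spaces, put
$s_k(T)=\inf\{\|T-A\|:\rank A<k\}$. For $0<p<\infty$, the Schatten class
$\Sch_p$ is defined by the condition $\sum_ks_k(T)^p<\infty$.

In this paper $n\ge2$, and $\Omega=\{\rho<0\}\subset\C^n$ is a bounded
pseudoconvex domain. We assume that $\rho\in C^\infty(\C^n)$, that
$\rho>0$ outside $\overline\Omega$, and that $d\rho\ne0$ on
$\partial\Omega$. Let $1\le q\le n-1$. On $(0,q)$-forms, consider
\[
 Q(u)=\|\db u\|^2+\|\db^*u\|^2,\qquad
 \operatorname{Dom}Q=\operatorname{Dom}\db\cap\operatorname{Dom}\db^*.
\]
The associated self-adjoint operator is the $\db$-Neumann Laplacian
$\Box_q$. It has a bounded inverse $N_q$; see \cite{Straube}. Its
min--max values are
\[
 \lambda_k^q=\inf_{\substack{X\subset\operatorname{Dom}Q\\ \dim X=k}}\
 \sup_{0\ne u\in X}\frac{Q(u)}{\|u\|^2}=\frac1{s_k(N_q)}.
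\]
The operator $N_q$ is compact exactly when $\lambda_k^q\to\infty$.
In that case these numbers are the eigenvalues of $\Box_q$.

Let $x\in\partial\Omega$, and let $\phi:(\C,0)\to(\C^n,x)$ be a
nonconstant holomorphic germ. Its order of contact is
$\nu(\rho\circ\phi)/\nu(\phi-x)$, where $\nu$ denotes the order of
vanishing at $0$. Catlin's $q$-type $D_q(x)$ is the supremum of the
numbers $m$ with the following property \cite{Catlin87}. There is an
analytic germ $V$ of pure dimension $q$ at $x$ such that $V\cap S$
contains a curve with order of contact at least $m$, for all $S$ in a
dense open set of complex $(n-q+1)$-planes through $x$. One always has
$D_q(x)\ge2$. The number $D_1(x)$ is the D'Angelo type \cite{DAngelo}.
We say that $\Omega$ has finite $q$-type if $D_q(x)<\infty$ for every
$x\in\partial\Omega$.

Catlin proved that finite $q$-type is equivalent to a subelliptic
estimate for $(0,q)$-forms \cite{Catlin83,Catlin87}. Such an estimate
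places $N_q$ in a Schatten class. Our first problem is the converse.
It does not follow from Catlin's theorem, because a Schatten condition
carries no evident Sobolev gain. Fu solved the problem in $\C^2$
\cite{Fu}. In $\C^n$, he proved that polynomial growth of $\lambda_k^q$
forces finite $(n-1)$-type. This settles the degree $q=n-1$ and leaves
the degrees $q\le n-2$ open.

There is a parallel question on the Bergman space $A^2(\Omega)$.
Let $P$ be the Bergman projection, and put $H_\psi f=(I-P)(\psi f)$.
Schatten criteria for Hankel and Toeplitz operators are known on several
classes of finite-type domains; see \cite{KLR,XYY,LLW}. Dong and Xu
obtained summing criteria and approximation rates on convex domains of
finite type \cite{DX}. In these papers finite type is a hypothesis.
We ask whether it is forced by the Schatten condition.

Our second problem concerns the extreme case of infinite type. Does a
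$q$-dimensional variety in $\partial\Omega$ prevent compactness of $N_q$?
The question is discussed in \cite{FS01,Straube,DallAra}. The answer is
yes when $q=n-1$, by an argument due to Catlin in $\C^2$; see
\cite[Chapter~4]{Straube}. It is also yes on convex domains \cite{FS98}.
\c{S}ahuto\u{g}lu and Straube proved that a boundary disc prevents
compactness of $N_1$ if the Levi form has only one zero eigenvalue at
one of its points \cite{SS}. Dall'Ara treated discs in $\C^3$ under a
finite regular $2$-type condition \cite{DallAra}. We seek the exact
spectral effect of a boundary variety without further assumptions.

\subsection{Main results}

The first theorem solves the first problem in all degrees.

\begin{theorem}\label{thm:type}
Let $1\le q\le n-1$. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Omega$ has finite $q$-type;
\item $N_q\in\Sch_p$ for some $p<\infty$;
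\item $\lambda_k^q\ge ck^{1/p}$ for some $c>0$, some $p<\infty$, and
all $k$.
\end{enumerate}
If \textup{(ii)} or \textup{(iii)} holds with exponent $p$, then
$D_q(x)\le4p$ for every $x\in\partial\Omega$.
\end{theorem}

Thus any polynomial growth of the eigenvalues implies a subelliptic
estimate. In degree one, it is enough to test on holomorphic functions.
Let $M_j$ be multiplication by $z_j$ on $A^2(\Omega)$.

\begin{theorem}\label{thm:hankel}
The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Omega$ has finite D'Angelo type;
\item $H_{\bar z_1},\ldots,H_{\bar z_n}\in\Sch_p$ for some $p<\infty$;
\item all commutators $[M_i^*,M_j]$ belong to $\Sch_p$ for some
$p<\infty$.
\end{enumerate}
If $s_k(H_{\bar z_j})=O(k^{-1/p})$ for all $j$, then $D_1(x)\le2p$ for
every $x\in\partial\Omega$.
\end{theorem}

The next two theorems answer the second question.

\begin{theorem}\label{thm:variety}
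Suppose that $\partial\Omega$ contains a complex manifold of dimension
$q\ge1$. There are constants $c,C>0$ such that
\[
 \lambda_k^q\le C\log k,\qquad
 \max_js_k(H_{\bar z_j})\ge\frac c{\sqrt{\log k}},\qquad k\ge2.
\]
\end{theorem}

\begin{theorem}\label{thm:model}
Let $n\ge3$, and let $\Omega_0\subset\C^{n-1}$ be any bounded
pseudoconvex domain with $C^\infty$ boundary. Let $\mu_k>0$ satisfy
$\mu_k=o(\log k)$. There is a bounded pseudoconvex domain
$\Omega\subset\C^n$ with $C^\infty$ boundary such that
\[
 \Omega\cap\{z_n=0\}=\Omega_0\times\{0\}
\]
and, for $1\le q\le n-1$, the operator $N_q$ is compact and
$\lambda_k^q\ge\mu_k$ for all large $k$.
\end{theorem}

Here $\partial\Omega_0$ may contain a manifold of dimension $n-2$.
Hence the logarithm in Theorem~\ref{thm:variety} is optimal for
$q\le n-2$, and the second question has a negative answer in these
degrees. We know of no earlier example with a boundary disc and compact
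$N_1$. Theorems~\ref{thm:variety} and~\ref{thm:model} give more than
such an example, since they locate the threshold rate.

\subsection{Applications and method}

Catlin's property (P) implies compactness of $N_1$ \cite{Catlin84}.
The two conditions agree on smooth complete Hartogs domains in $\C^2$
\cite{CF}. Corollary~\ref{cor:disc} shows that they differ on smooth
complete Hartogs domains in $\C^3$.

Parts of our proof resemble the method of Dong and Xu
\cite[Theorem~1.4 and Section~4.2]{DX}. They rescale McNeal polydiscs
and select points with a diagonally dominant kernel matrix. A radial
moment on each cell recovers a point value. A comparison of ranks then
bounds the approximation numbers from below. Their estimates are
uniform because the domain is convex and of finite type.

A general pseudoconvex domain has no comparable system of polydiscs.
We use one thin cell at distance $\delta$ from the boundary and accept a
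loss of any fixed power of $\delta$. Pseudoconvexity produces about
$\delta^{-1/2}$ parallel copies of the cell. Kernel synthesis separates
their centers. The polynomial losses then enter the final bound only
through $\log(1/\delta)$. For Hankel operators this is a consequence of
the maximum principle for a Gram determinant. For $\Box_q$ it comes from
replacing a weight by its local Taylor polynomials.

Several ideas have earlier sources. Catlin tested
$\db$-estimates against manifolds close to the boundary \cite{Catlin83}.
Fu counted test forms along the missing tangential direction \cite{Fu}.
Further credits are given in the sections where they are needed.

Section~\ref{sec:geometry} constructs the cells and the interpolating
functions. Sections~\ref{sec:hankel} and~\ref{sec:neumann} prove
Theorems~\ref{thm:type} to~\ref{thm:variety}.
Section~\ref{sec:model} constructs the domains of
Theorem~\ref{thm:model}.

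\section{Geometry and operator ideals}\label{sec:geometry}

Let $B_r$ be the open ball of radius $r$ about $0$ in $\C^q$. Put
$\partial\rho(z)\xi=\sum_j\xi_j\,\partial\rho/\partial z_j(z)$.
The letters $c,C$ denote positive constants whose values may change.

\subsection{Flat cells}

\begin{definition}
A \emph{frame} at $x\in\partial\Omega$ consists of a linear surjection
$\ell:\C^n\to\C^q$, a vector $\bn\in\ker\ell$, and a ball $U$ about $x$
such that $|2\partial\rho(z)\bn-1|\le1/10$ on $U$. Let
$0<\delta\le\tau\le1$. A \emph{$(\tau,\delta)$-cell} is a holomorphic map
$\gamma:B_1\to U$ with
\[
 \ell\gamma(\zeta)=\ell\gamma(0)+\tau\zeta,\qquad
 |\rho(\gamma(\zeta))|\le\delta\qquad(\zeta\in B_1).
\]
\end{definition}

In statements about a given cell, constants depend only on $\Omega$,
$\rho$, and the frame. The same holds for the bound implicit in the
phrase ``$\delta$ is small.'' The first part of the next lemma is in the
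spirit of \cite[Section~3]{Catlin87}.

\begin{lemma}\label{lem:cells}
\textup{(i)} Let $1<m<D_q(x)$. There are a frame at $x$ and a constant
$C$ such that a $(\tau,C\tau^m)$-cell exists for every small $\tau$.

\textup{(ii)} Suppose that $\partial\Omega$ contains a complex manifold
of dimension $q$. There are a frame and a number $\tau$ such that a
$(\tau,\delta)$-cell exists for every $\delta\le\tau$.
\end{lemma}

\begin{proof}
For (i), let $x=0$. Choose a germ $V$ and a dense open set $W$ of planes
as in the definition of $D_q$. Consider the subspaces $E$ of dimension
$n-q$ that meet the tangent cone of $V$ only at $0$ and are not contained
in $\ker\partial\rho(0)$. They form a dense open set. Hence one of them
lies in a member of $W$. Choose $\ell$ with kernel $E$, and choose
$\bn\in E$ with $2\partial\rho(0)\bn=1$. A small ball $U$ completes the
frame.

Near $0$, the map $\ell|_V$ is a finite branched covering, and
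$|z|\le C|\ell z|$ on $V$. It is unbranched off the zero set of a nonzero
holomorphic germ $\Delta$; see \cite{Chirka}. Put
$S_a=\ell^{-1}(\C(1,a))$ for $a\in\C^{q-1}$. After a linear change in
$\C^q$, there is $\varepsilon>0$ such that, for $|a|\le\varepsilon$, we
have $S_a\in W$ and the initial form of $\Delta$ is nonzero at $(1,a)$.
The covering is therefore unbranched over
\[
 \{s(1,a):0<|s|<\varepsilon',\ |a|<\varepsilon\}
\]
for some $\varepsilon'>0$. This set is the product of a punctured disc
and a ball. Each of the finitely many components above it has an
injective holomorphic parametrization $\Phi_i(t,a)$ with
\[
 \ell\Phi_i(t,a)=t^{\nu_i}(1,a),\qquad |\Phi_i(t,a)|\le C|t|^{\nu_i}.
\]
The maps $\Phi_i$ extend holomorphically to $t=0$.

Every curve in $V\cap S_a$ through $0$ is a reparametrization of some
$\Phi_i(\cdot,a)$. Reparametrization does not change the order of
contact. Thus the sets
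\[
 A_i=\{a:\nu(\rho\circ\Phi_i(\cdot,a))\ge m\nu_i\}
\]
cover $\{|a|<\varepsilon\}$. They are relatively closed, so one of them
contains a closed ball $A$ with center $a_0$. Taylor's formula gives
$|\rho(\Phi_i(t,a))|\le C|t|^{m\nu_i}$ for $a\in A$. For small $s>0$, the
ball with center $s(1,a_0)$ and radius $\tau=cs$ lies in the cone over
$A$. A branch of $(\ell|_V)^{-1}$ on this ball, with values in the $i$th
component, is the required cell. When $q=1$, the variable $a$ is absent.

For (ii), let $x$ be a point of the manifold. Its tangent space lies in
$\ker\partial\rho(x)$. Choose $\bn$ with $2\partial\rho(x)\bn=1$. Then
choose $\ell$ that annihilates $\bn$ and is injective on this tangent
space. The inverse function theorem gives the cell.
\end{proof}

Along a complex manifold in a pseudoconvex boundary, the argument of the
normal is pluriharmonic \cite{BF}. We need a quantitative form of this
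fact. For a cell $\gamma$, put
\[
 A(\zeta)=2\partial\rho(\gamma(\zeta))\bn,\qquad \theta=\arg A.
\]
Then $|\theta|\le1/8$. By Cauchy's estimate, $\theta$ is uniformly
Lipschitz on $B_{7/8}$. Taylor's formula gives, for $y$ in any fixed
bounded subset of $\C$,
\begin{equation}\label{eq:taylor}
 |\rho(\gamma(\zeta)+y\bn)-\Re(A(\zeta)y)|\le\delta+C|y|^2.
\end{equation}

\begin{lemma}\label{lem:phase}
Let $\gamma$ be a $(\tau,\delta)$-cell with $\delta$ small. There is a
holomorphic function $h$ on $B_{1/4}$ such that $|h|\le C$ and
$|\theta-\Im h|\le C\sqrt\delta$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:mean}
 \left|\theta(a)-\frac1{2\pi}\int_0^{2\pi}\theta(a+e^{it}b)\,dt\right|
 \le C\sqrt\delta,\qquad |a|\le\tfrac12,\quad |b|\le\tfrac14.
\end{equation}
Let $g$ be holomorphic on the unit disc, with $\Re g(0)=0$ and
$\Im g(\lambda)=\theta(a+\lambda b)$ for $|\lambda|=1$. The boundary data
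are uniformly Lipschitz. Hence $g$ is continuous on the closed disc and
$|g|\le C$. Also $|\Im g|\le1/8$. The function
$A(a+\lambda b)e^{-g(\lambda)}$ therefore has real part at least $c$ on
the closed disc. It is real on the circle. Put
\[
 \Gamma_y(\lambda)=\gamma(a+\lambda b)+ye^{-g(\lambda)}\bn,\qquad
 Y=\{y\in\C:-\Re y>C_1(\delta+|y|^2)\}.
\]
Fix $C_1$ large. For small $\delta$, the set $Y$ is a nonempty open disc
centered on the real axis. By \eqref{eq:taylor}, the boundary circle of
$\Gamma_y$ lies in $\Omega$ for every $y\in Y$. If $y\in Y$ is real, the
whole closed disc lies in $\Omega$.

The set of $y\in Y$ for which the closed disc lies in $\Omega$ is open.
It is also closed in $Y$. Indeed, $-\log\dist(\cdot,\partial\Omega)$ is
plurisubharmonic, so such a disc is no closer to $\partial\Omega$ than
its boundary circle. Thus $\Gamma_y(0)\in\Omega$ for all $y\in Y$.
Take $y=-3C_1\delta\pm i\sqrt\delta$. These points belong to $Y$ for
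small $\delta$. The two signs in \eqref{eq:taylor} give
\[
 \sqrt\delta\,\bigl|\Im\bigl(A(a)e^{-g(0)}\bigr)\bigr|\le C\delta.
\]
Hence $|\theta(a)-\Im g(0)|\le C\sqrt\delta$. This is \eqref{eq:mean}.

Fix a radial function $\beta\in C_c^\infty(B_{1/8})$ of integral one,
and put $\tilde\theta=\theta*\beta$ on $B_{1/4}$. By \eqref{eq:mean},
$|\tilde\theta-\theta|\le C\sqrt\delta$. Let $\xi$ be a unit vector, and
write points of $\C^q$ as $b+\lambda\xi$ with $b\perp\xi$. The function
$\partial_\lambda\partial_{\bar\lambda}\beta$ is radial in $\lambda$, and
its integral in $\lambda$ is zero. Apply \eqref{eq:mean} on each line
parallel to $\xi$. We obtain
$|\partial_\lambda\partial_{\bar\lambda}\tilde\theta|\le C\sqrt\delta$.
By polarization, the complex Hessian of $\tilde\theta$ is
$O(\sqrt\delta)$.

On a ball, a smooth bounded $\db$-closed $(0,1)$-form has a
$\db$-primitive with a comparable bound on its supremum
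\cite[Chapter~V]{Range}. Hence there are holomorphic functions $h_j$ on
$B_{1/4}$ with
$|\partial\tilde\theta/\partial\zeta_j-h_j|\le C\sqrt\delta$. They are
uniformly bounded. Put
\[
 h(\zeta)=i\tilde\theta(0)+2i\int_0^1\sum_j\zeta_jh_j(t\zeta)\,dt.
\]
Integration along the segment from $0$ to $\zeta$ gives
$|\Im h-\tilde\theta|\le C\sqrt\delta$.
\end{proof}

\subsection{Kernel synthesis}

We use the Ohsawa--Takegoshi theorem \cite{OT} in the following form.
A square integrable holomorphic function on the intersection of $\Omega$
with a complex affine line extends to an element of $A^2(\Omega)$. The
norm increases by a factor depending only on $n$ and the diameter of
$\Omega$.

\begin{proposition}\label{prop:synthesis}
Let $\gamma$ be a $(\tau,\delta)$-cell with $\delta$ small. There are an
integer $J$ with $c\delta^{-1/2}\le J\le\delta^{-1/2}$, holomorphic maps
$\gamma_1,\ldots,\gamma_J:B_{1/4}\to\Omega$, and functions
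$f_1,\ldots,f_J\in A^2(\Omega)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\ell\gamma_j=\ell\gamma$, and
$\dist(\gamma_j(\zeta),\partial\Omega)\ge c\delta$ for
$\zeta\in B_{1/4}$;
\item the points $\gamma_1(\zeta),\ldots,\gamma_J(\zeta)$ are distinct
for each $\zeta$;
\item $\|f_j\|\le C$, $f_j(\gamma_j(0))=1$, and $f_j(\gamma_l(0))=0$ for
$l\ne j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $h$ from Lemma~\ref{lem:phase}, and put $R=|Ae^{-h}|$. Then
$c\le R\le C$ and $|Ae^{-h}-R|\le C\sqrt\delta$. By \eqref{eq:taylor},
\[
 \bigl|\rho\bigl(\gamma(\zeta)+ye^{-h(\zeta)}\bn\bigr)-R(\zeta)\Re y\bigr|
 \le C\delta,\qquad |y|\le2\sqrt\delta.
\]
Fix a large constant $b\ge1$. For $|y|\le2\sqrt\delta$, the value of
$\rho$ above is at most $-\delta$ when $\Re y\le-b\delta$. It is positive
when $\Re y\ge b\delta/2$. Put $J=\lfloor\delta^{-1/2}/(8b)\rfloor$ and
\[
 y_j=-b\delta+8ibj\delta,\qquad y_j^*=b\delta+8ibj\delta,\qquad
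 \gamma_j=\gamma+y_je^{-h}\bn\qquad(1\le j\le J).
\]
Statements (i) and (ii) follow.

The slice $\Omega'=\{y:\gamma(0)+ye^{-h(0)}\bn\in\Omega\}$ has bounded
diameter. It misses the discs $|y-y_j^*|\le b\delta/2$. Hence the
functions
\[
 F_j(y)=\left(\frac{2b\delta}{y_j^*-y}\right)^2
\]
are holomorphic on $\Omega'$ and bounded by $16$. Moreover,
\[
 F_j(y_j)=1,\qquad |F_j(y_l)|=\frac1{1+16(j-l)^2}.
\]
The off-diagonal row and column sums of this matrix are less than $1/4$.
Its inverse therefore has norm at most $4/3$ on $\ell^1$. Thus there are
linear combinations of the $F_j$ that are bounded by $22$ on $\Omega'$
and take the values required in (iii). Extend them to $\Omega$ by the
Ohsawa--Takegoshi theorem.
\end{proof}

\subsection{Consequences of finite type}

The next proposition contains the known directions of our criteria.

\begin{proposition}\label{prop:known}
If $\Omega$ has finite $q$-type, then $\lambda_k^q\ge ck^\varepsilon$ for
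some $\varepsilon>0$. On every $\Omega$,
\begin{equation}\label{eq:HN}
 s_k(H_{\bar z_j})^2\le\frac1{\lambda_k^1},\qquad
 [M_i^*,M_j]=H_{\bar z_j}^*H_{\bar z_i}.
\end{equation}
\end{proposition}

\begin{proof}
Catlin's theorem \cite{Catlin87} and a partition of unity give $s>0$ with
$\|u\|_{W^s(\Omega)}^2\le CQ(u)$ on $\operatorname{Dom}Q$. The singular
values of the inclusion $W^s(\Omega)\to L^2(\Omega)$ are
$O(k^{-s/(2n)})$. Hence $\lambda_k^q\ge ck^{s/n}$.

For $f\in A^2(\Omega)$, put $u=f\,d\bar z_j$. Kohn's formula gives
$H_{\bar z_j}f=\db^*N_1u$. Therefore
$\|H_{\bar z_j}f\|^2=\langle N_1u,u\rangle$, and $\|u\|=\|f\|$. This
proves the inequality in \eqref{eq:HN}. The identity follows from
$M_i^*f=P(\bar z_if)$.
\end{proof}

\section{Big Hankel operators}\label{sec:hankel}

In this section $q=1$, so $\ell$ is a linear function. We study the
bundle spanned by the Bergman kernels along the parallel cells. The use
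of curvature for such bundles of eigenvectors goes back to Cowen and
Douglas \cite{CD}.

\begin{proposition}\label{prop:hankel}
Suppose that a one-dimensional $(\tau,\delta)$-cell exists and that
$\delta$ is small. Then
\[
 s_k(H_{\bar\ell})\ge\frac{c\tau}{\sqrt{\log(1/\delta)}},
 \qquad 1\le k\le c\delta^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $K$ be the Bergman kernel. With the data of
Proposition~\ref{prop:synthesis}, define the synthesis map
\[
 S(\zeta):\C^J\to A^2(\Omega),\qquad
 S(\zeta)a=\sum_ja_jK(\cdot,\gamma_j(\zeta)),\qquad |\zeta|<\tfrac14.
\]
It is antiholomorphic in $\zeta$. It is injective, since polynomials
interpolate at distinct points. Put $G=S^*S$.

The submean inequality gives
$K(\gamma_j(\zeta),\gamma_j(\zeta))\le C\delta^{-2n}$. By Hadamard's
inequality, $\det G\le(C\delta^{-2n})^J$. At the center,
$\langle S(0)a,f_j\rangle=a_j$. Hence $\|S(0)a\|^2\ge c|a|^2/J$, and
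$\det G(0)\ge(c\sqrt\delta)^J$. It follows that
\[
 \log\det G(\zeta)-\log\det G(0)\le CJ\log(1/\delta).
\]
Let $M$ be the minimum of
$\partial_\zeta\partial_{\bar\zeta}\log\det G$ on $|\zeta|\le1/5$.
The function $\log\det G-M|\zeta|^2$ is subharmonic there. The maximum
principle gives $M\le CJ\log(1/\delta)$. Fix a point $\zeta$ where the
minimum is attained.

Put $S'=\partial S/\partial\bar\zeta$. Let $\Pi=SG^{-1}S^*$ be the
orthogonal projection onto the range $E$ of $S(\zeta)$. We have
\[
 \partial_{\bar\zeta}G=S^*S',\qquad \partial_\zeta G=S'^*S,\qquad
 \partial_\zeta\partial_{\bar\zeta}G=S'^*S'.
\]
Define $B:E\to A^2(\Omega)$ by $B(Sa)=(I-\Pi)S'a$. Then
\[
 M=\operatorname{tr}\bigl(G^{-1}S'^*(I-\Pi)S'\bigr)=\|B\|_{\Sch_2}^2.
\]
At most $J/2$ singular values of $B$ exceed $(2M/J)^{1/2}$. Thus there is
a subspace $X\subset E$ with
\begin{equation}\label{eq:Bsmall}
 \dim X\ge J/2,\qquad
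 \|Bf\|\le C\sqrt{\log(1/\delta)}\,\|f\|\quad(f\in X).
\end{equation}

Let $T$ be multiplication by $(\ell-\ell\gamma(0))/\tau$ on
$A^2(\Omega)$. Since $\ell\gamma_j=\ell\gamma$, we have
$(T^*-\bar\zeta)S(\zeta)=0$ identically in $\zeta$. Differentiation gives
$(T^*-\bar\zeta)S'=S$. Consequently, $(T^*-\bar\zeta)Bf=f$ for $f\in E$,
and
\[
 \|f\|^2=\langle Bf,(T-\zeta)f\rangle\le\|Bf\|\,\|(T-\zeta)f\|.
\]
Adding a constant to the symbol does not change a Hankel operator.
Hence, for $f\in E$,
\[
 \tau^{-2}\|H_{\bar\ell}f\|^2
 =\|(T-\zeta)f\|^2-\|(T^*-\bar\zeta)f\|^2=\|(T-\zeta)f\|^2.
\]
By \eqref{eq:Bsmall},
$\|H_{\bar\ell}f\|\ge c\tau(\log(1/\delta))^{-1/2}\|f\|$ on $X$.
An operator of rank less than $\dim X$ annihilates a unit vector of $X$.
This proves the proposition.
\end{proof}

The operator $H_{\bar\ell}$ is a linear combination of the operators
$H_{\bar z_j}$. Therefore
\begin{equation}\label{eq:kyfan}
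 s_{nk}(H_{\bar\ell})\le C\max_js_k(H_{\bar z_j}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hankel}]
Proposition~\ref{prop:known} shows that (i) implies (ii), and that (ii)
and (iii) are equivalent. Condition (ii) gives
$s_k(H_{\bar z_j})=O(k^{-1/p})$. Assume this bound, and let
$1<m<D_1(x)$. Apply Proposition~\ref{prop:hankel} to the cells of
Lemma~\ref{lem:cells}(i), with $k$ comparable to $\tau^{-m/2}$.
Together with \eqref{eq:kyfan}, it gives
\[
 \frac{\tau}{\sqrt{\log(1/\tau)}}\le C\tau^{m/(2p)}
\]
for all small $\tau$. Hence $m\le2p$, and so $D_1(x)\le2p$.
\end{proof}

\section{The \texorpdfstring{$\db$}{dbar}-Neumann operator}
\label{sec:neumann}

For $q>1$, we compare $\Box_q$ with a weighted Laplacian. The comparison
uses the standard localization of a quadratic form by a partition of
unity. On each piece, the first Taylor polynomial of the weight is
pluriharmonic and can be removed by a holomorphic factor.

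Fix a $(\tau,\delta)$-cell $\gamma$, and regard
\[
 \zeta=\frac{\ell z-\ell\gamma(0)}{\tau}\in\C^q
\]
as a function of $z\in\C^n$. Fix a smooth real function $\Theta$ on
$\C^q$ that equals $0$ for $|\zeta|\le1/16$ and equals $1$ for
$|\zeta|\ge1/8$. For $T\ge1$, put
\[
 \phi=-T\Theta(\zeta),\qquad \|u\|_\phi^2=\int_\Omega|u|^2e^{-\phi}\,dv,
\]
where $dv$ is Lebesgue measure. Let $\db_\phi^*$, $Q_\phi$, and
$\Box_\phi$ be the corresponding weighted objects on $(0,q)$-forms.
The forms $Q_\phi$ and $Q$ have the same domain. If $\iota_j$ denotes
contraction with $\partial/\partial\bar z_j$, then on this domain
\[
 \db^*u=-\sum_j\frac{\partial}{\partial z_j}\iota_ju,\qquad
 \db_\phi^*u=\db^*u+\sum_j\frac{\partial\phi}{\partial z_j}\iota_ju.
\]

\subsection{Local Taylor approximation of the weight}

\begin{lemma}\label{lem:weight}
There is a constant $C_2$ with the following property. Suppose that
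$\lambda_k^q\ge C_2T\tau^{-2}$. Then the spectral projection $E_\phi$ of
$\Box_\phi$ for the interval $[0,1)$ has rank at most $C_2T^qk$.
If $\db u=0$ and $E_\phi u=0$, there is a $(0,q-1)$-form $v$ with
\[
 \db v=u,\qquad \|v\|_\phi\le\|u\|_\phi.
\]
\end{lemma}

\begin{proof}
Choose a real function $\eta\in C_c^\infty(\C^q)$ with
$\sum_{a\in\mathbb Z^{2q}}\eta(\cdot-a)^2=1$. Put
$\eta_a(\zeta)=\eta(\sqrt T\zeta-a)$. At most $CT^q$ of these functions
have support meeting $\overline{B_{1/8}}$. Keep them, and replace all the
others by the square root $\eta_*$ of the sum of their squares. We obtain
at most $CT^q$ Lipschitz functions, still denoted by $\eta_a$, such that
\[
 \sum_a\eta_a^2=1,\qquad \sum_a|\nabla_z\eta_a|^2\le CT\tau^{-2}.
\]

For $a\ne*$, take the first-order Taylor polynomial of $\phi$ at a point
of the support of $\eta_a$. Write it as $2\Re h_a$, with $h_a$ affine and
holomorphic in $\zeta$. Put $h_*=-T/2$. The second derivatives of $\phi$
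in $\zeta$ are $O(T)$. For $a\ne*$, the support of $\eta_a$ has diameter
$O(T^{-1/2})$. On the support of $\eta_*$, we have $\phi=-T$ and
$\nabla\phi=0$. Hence, on the support of each $\eta_a$,
\begin{equation}\label{eq:localweight}
 |\phi-2\Re h_a|\le C,\qquad
 |\nabla_z(\phi-2\Re h_a)|\le C\sqrt T\,\tau^{-1}.
\end{equation}

For $u\in\operatorname{Dom}Q$, put $u_a=\eta_ae^{-h_a}u$. Lipschitz
multipliers preserve $\operatorname{Dom}Q$, and
\begin{align*}
 e^{h_a}\db u_a&=\eta_a\db u+\db\eta_a\wedge u,\\
 e^{h_a}\db^*u_a&=\eta_a\db_\phi^*u+\sum_j\left(
 \eta_a\frac{\partial(2\Re h_a-\phi)}{\partial z_j}
 -\frac{\partial\eta_a}{\partial z_j}\right)\iota_ju.
\end{align*}
By \eqref{eq:localweight},
\begin{equation}\label{eq:IMS}
 \sum_a\|u_a\|^2\ge c\|u\|_\phi^2,\qquad
 \sum_aQ(u_a)\le CQ_\phi(u)+CT\tau^{-2}\|u\|_\phi^2.
\end{equation}

Put $\Lambda=C_2T\tau^{-2}$. The spectral projection $E$ of $\Box_q$ for
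$[0,\Lambda)$ has rank less than $k$. The conditions $Eu_a=0$ for all $a$
define a subspace of $\operatorname{Dom}Q$ of codimension at most
$CT^qk$. On this subspace, $Q(u_a)\ge\Lambda\|u_a\|^2$. If $C_2$ is large,
\eqref{eq:IMS} gives $Q_\phi(u)\ge\|u\|_\phi^2$ there. Thus the subspace
meets the range of $E_\phi$ only at $0$. This proves the rank bound.

Let $\db u=0$ and $E_\phi u=0$. The spectral theorem gives $g$ with
$\Box_\phi g=u$ and $\langle u,g\rangle_\phi\le\|u\|_\phi^2$. The form
$\db_\phi^*\db g=u-\db\db_\phi^*g$ is both $\db$-closed and orthogonal to
$\ker\db$. Hence it vanishes. Put $v=\db_\phi^*g$. Then $\db v=u$ and
$\|v\|_\phi^2=\langle u,g\rangle_\phi\le\|u\|_\phi^2$.
\end{proof}

\subsection{Local moments and the spectral bound}

\begin{proposition}\label{prop:neumann}
Suppose that a $q$-dimensional $(\tau,\delta)$-cell exists and that
$\delta$ is small. Then
\[
 \lambda_k^q\le\frac{C\log(1/\delta)}{\tau^2},\qquad
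 1\le k\le\frac{c\,\delta^{-1/2}}{(\log(1/\delta))^q}.
\]
\end{proposition}

\begin{proof}
Put $T=(4n+2)\log(1/\delta)$, and use the data of
Proposition~\ref{prop:synthesis}. Choose $c$ so that $C_2T^qk<J$ for the
stated values of $k$. Suppose that $\lambda_k^q\ge C_2T\tau^{-2}$.
We derive a contradiction.

Fix a radial function $\chi\in C_c^\infty(B_{1/16})$ of integral one.
For $f\in A^2(\Omega)$, put
\[
 u_f=\chi(\zeta)f\,d\bar\zeta_1\wedge\cdots\wedge d\bar\zeta_q.
\]
This form is $\db$-closed. Since $\phi=0$ on its support,
$\|u_f\|_\phi\le C\tau^{-q}\|f\|$. The functions $f_j$ are linearly
independent, and $\rank E_\phi<J$. Hence their span contains a function
$f\ne0$ with $E_\phi u_f=0$. Proposition~\ref{prop:synthesis}(iii) gives
\begin{equation}\label{eq:interp}
 \|f\|\le C\delta^{-1/2}\max_j|f(\gamma_j(0))|.
\end{equation}
By Lemma~\ref{lem:weight}, there is a solution of $\db v=u_f$ with
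\begin{equation}\label{eq:decay}
 \|v\|_{L^2(\Omega\cap\{|\zeta|\ge1/8\})}
 \le e^{-T/2}\|v\|_\phi\le Ce^{-T/2}\tau^{-q}\|f\|.
\end{equation}

Fix $j$, and put
\[
 \Psi(\zeta,y)=\gamma_j(\zeta)+y,\qquad
 \zeta\in B_{1/5},\quad y\in\ker\ell,\quad |y|<c\delta.
\]
This map is biholomorphic onto an open subset of $\Omega$. Its
derivatives are uniformly bounded, by Cauchy's estimate. Its real
Jacobian is a fixed multiple of $\tau^{2q}$. Let $v_l$ be the coefficient
in $\Psi^*v$ of the product of all $d\bar\zeta_i$ with $i\ne l$. The
coefficient of $d\bar\zeta_1\wedge\cdots\wedge d\bar\zeta_q$ in the
equation $\db\Psi^*v=\Psi^*u_f$ is
\begin{equation}\label{eq:div}
 \sum_{l=1}^q(-1)^{l-1}\frac{\partial v_l}{\partial\bar\zeta_l}
 =\chi(\zeta)\,f(\Psi(\zeta,y)),
\end{equation}
in the sense of distributions.

Fix $\sigma\in C_c^\infty(B_{1/5})$ with $\sigma=1$ on $B_{1/8}$. Choose
a smooth radial function $\beta(y)$ of integral one, compactly supported
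in $|y|<c\delta$, with $\|\beta\|_{L^2}\le C\delta^{-(n-q)}$. Test
\eqref{eq:div} against $\sigma(\zeta)\beta(y)$. By the mean value
property, the right side gives $f(\gamma_j(0))$. On the left, the
derivatives fall on $\sigma$ and vanish on $B_{1/8}$. The
Cauchy--Schwarz inequality and \eqref{eq:decay} yield
\[
 |f(\gamma_j(0))|
 \le C\delta^{-(n-q)}\tau^{-q}\|v\|_{L^2(\Omega\cap\{|\zeta|\ge1/8\})}
 \le C\delta^{-2n}e^{-T/2}\|f\|=C\delta\|f\|.
\]
Here we used $\delta\le\tau$. Combining this with \eqref{eq:interp} gives
$1\le C\sqrt\delta$. This is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Since $s_k(N_q)=1/\lambda_k^q$, condition (ii) implies (iii) with the
same exponent. Condition (iii) implies (ii) with any larger exponent.
Proposition~\ref{prop:known} shows that (i) implies (iii).

Assume (iii), and let $1<m<D_q(x)$. Apply Proposition~\ref{prop:neumann}
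to the cells of Lemma~\ref{lem:cells}(i), with the largest permitted $k$.
For all small $\tau$, we obtain
\[
 \left(\frac{\tau^{-m/2}}{(\log(1/\tau))^q}\right)^{1/p}
 \le\frac{C\log(1/\tau)}{\tau^2}.
\]
Hence $m\le4p$. This proves $D_q(x)\le4p$ and also (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variety}]
Use Lemma~\ref{lem:cells}(ii), where $\tau$ is fixed. For large $k$, take
$\delta=k^{-3}$. Proposition~\ref{prop:neumann} gives
$\lambda_k^q\le C\log k$. The boundary also contains a disc. Apply
Proposition~\ref{prop:hankel} to it, with the index $nk$, and use
\eqref{eq:kyfan}. This gives the Hankel bound for large $k$. The
remaining values of $k$ follow by monotonicity.
\end{proof}

\section{Model domains and the logarithmic endpoint}\label{sec:model}

We construct a Hartogs domain over $\Omega_0$. Its defining weight has a
complex Hessian that tends to infinity at $\partial\Omega_0$. Conditions
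of this kind give compactness in weighted $L^2$ spaces; compare
\cite{HH}. Our weight grows more slowly than the logarithm of the
reciprocal boundary distance. This makes the resulting boundary smooth.

Write points of $\C^n$ as $(z,w)\in\C^{n-1}\times\C$. For a real function
$F$, put $\Lev F(\xi)=\sum F_{z_j\bar z_k}\xi_j\bar\xi_k$. Constants in
this section may depend on $\Omega_0$ and on the sequence $(\mu_k)$.

\subsection{The domains}

By the theorem of Diederich and Forn\ae ss \cite{DF}, there are a smooth
defining function $r$ for $\Omega_0$ and a number $0<\alpha<1$ such that
$-(-r)^\alpha$ is plurisubharmonic on $\Omega_0$. We take $r$ smooth on
$\C^{n-1}$ and positive outside $\overline{\Omega_0}$. For $L=-\log(-r)$,
the conclusion reads
\begin{equation}\label{eq:DF}
 \Lev L(\xi)\ge\alpha|\partial L\,\xi|^2.
\end{equation}
It is unchanged when $r$ is multiplied by a positive constant.

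Choose a smooth nondecreasing function $\vartheta$ with
$\vartheta'\le\alpha/2$ that equals $0$ on $(-\infty,0]$ and equals $1$
on some interval $[s_0,\infty)$. Choose positive numbers $L_j$ with
$L_{j+1}\ge L_j+s_0$ such that $\mu_k\le(j+1)^{-2}\log k$ whenever
$\log k\ge L_j$. Define $\psi$ on $[0,\infty)$ by
\[
 \psi(0)=0,\qquad \psi'(s)=1+\sum_{j\ge1}\vartheta(s-L_j).
\]
Then $0\le\psi''\le\alpha/2$, every higher derivative is bounded, and
$\psi(s)/s\to\infty$. The inverse function $\omega=\psi^{-1}$ is concave
and unbounded. It satisfies
\begin{equation}\label{eq:omega}
 0<\omega'\le1,\qquad
 \omega''=-(\psi''\circ\omega)(\omega')^3\ge-\tfrac\alpha2\omega'.
\end{equation}
If $L_j\le s<L_{j+1}$, then $\psi'\le j+1$ on $[0,s]$. Hence
$\omega(s)\ge s/(j+1)$, and so
\begin{equation}\label{eq:mu}
 \mu_k=o(\omega(\log k)).
\end{equation}

Multiply $r$ by a small constant so that $L\ge\psi(8/\alpha)$ on
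$\Omega_0$. Thus $\omega(L)\ge8/\alpha$. Put
\[
 b(z)=1+|z|^2,\qquad \varphi=b\,\omega(L),\qquad R=e^{-\varphi/2},
\]
and define
\[
 \Omega=\{(z,w):z\in\Omega_0,\ |w|<R(z)\}.
\]

\begin{lemma}\label{lem:domain}
The domain $\Omega$ is bounded and pseudoconvex, and its boundary is
$C^\infty$. Let $(z,w)\in\partial\Omega$ with $w\ne0$. Every complex
tangent vector $\xi=(\xi',\xi_n)$ at this point satisfies
\begin{equation}\label{eq:levi}
 \Lev\varphi(\xi')\ge c\,\omega(L(z))\,|\xi|^2.
\end{equation}
\end{lemma}

\begin{proof}
For $0<|w|<1$, put
\[
 G(z,w)=\exp\left(-\psi\left(\frac{\log|w|^{-2}}{b(z)}\right)\right),
 \qquad G(z,0)=0.
\]
Since $\psi(s)/s\to\infty$, we have $G=O(|w|^N)$ for every $N$, locally
uniformly in $z$. Near $w=0$, each derivative of $G$ is bounded by $G$
times a power of $1/|w|$. Hence $G$ is smooth for $|w|<1$ and flat on
$\{w=0\}$.

The closure of $\Omega$ lies in $\{|w|<1\}$. In this region,
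$\Omega=\{\rho<0\}$ with $\rho=r(z)+G(z,w)$. At a zero of $\rho$ with
$w\ne0$, we have $\partial\rho/\partial w\ne0$. At a zero with $w=0$, we
have $d\rho=dr\ne0$. Thus the boundary is smooth.

Write $X=|\partial L\,\xi'|$, and evaluate $\omega$ and its derivatives
at $L$. Equations \eqref{eq:DF} and \eqref{eq:omega} give
\[
 \Lev\varphi(\xi')\ge\omega|\xi'|^2-2\omega'|z||\xi'|X
 +\tfrac\alpha2b\,\omega'X^2.
\]
Since $|z|^2\le b$, we have
$2|z||\xi'|X\le\frac\alpha4bX^2+\frac4\alpha|\xi'|^2$. Therefore
\begin{equation}\label{eq:hess}
 \Lev\varphi(\xi')\ge\tfrac12\omega|\xi'|^2+\tfrac\alpha4\omega'X^2.
\end{equation}
In particular, $\varphi$ is plurisubharmonic. A Hartogs domain with such
a weight over a pseudoconvex base is pseudoconvex.

Where $w\ne0$, the function $\log|w|^2+\varphi$ is a local defining
function. Tangency means that $\xi_n=-w\,\partial\varphi\,\xi'$. By
\eqref{eq:hess},
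\[
 |\partial\varphi\,\xi'|^2
 \le C\bigl(\omega^2|\xi'|^2+(\omega')^2X^2\bigr)
 \le C\omega\,\Lev\varphi(\xi').
\]
Also $|w|^2=e^{-\varphi}\le e^{-\omega}$. Hence
$\omega|\xi_n|^2\le C\Lev\varphi(\xi')$. Together with \eqref{eq:hess},
this proves \eqref{eq:levi}.
\end{proof}

\subsection{A fiber estimate}

For $0<\kappa\le1$, put
$\Omega^\kappa=\{(z,w)\in\Omega:|w|\ge(1-\kappa)R(z)\}$.

\begin{lemma}\label{lem:fiber}
There is $C_0\ge1$ such that, for $1\le q\le n-1$, $0<\kappa\le1$, and
every $(0,q)$-form $u\in\operatorname{Dom}Q$,
\begin{equation}\label{eq:fiber}
 \int_{\Omega^\kappa}\omega(L)|u|^2\,dv\le C_0\kappa\,Q(u).
\end{equation}
\end{lemma}

\begin{proof}
We begin in one variable. If $f$ is smooth on $\{|w|\le R\}$, then
\begin{equation}\label{eq:disc}
 \int_{(1-\kappa)R<|w|<R}|f|^2\,dA
 \le C\kappa R^2\left(\int_0^{2\pi}|f(Re^{it})|^2\,dt
 +\int_{|w|<R}|f_{\bar w}|^2\,dA\right).
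\end{equation}
By scaling, take $R=1$. Write $f=h+g$, where $h$ is harmonic and $g$
vanishes on the circle. The quadratic means of $h$ increase with the
radius. Thus $h$ contributes at most $\kappa\int|f(e^{it})|^2dt$.
Integration by parts shows that $g_{\bar w}\perp h_{\bar w}$ and
\[
 \|\nabla g\|^2=4\|g_{\bar w}\|^2\le4\|f_{\bar w}\|^2.
\]
The Cauchy--Schwarz inequality along rays gives
$\int|g(se^{it})|^2dt\le\log(1/s)\|\nabla g\|^2$. Multiply by $s$ and
integrate over $1-\kappa<s<1$. This proves \eqref{eq:disc}.

Forms that are smooth on $\overline\Omega$ are dense in
$\operatorname{Dom}Q$ for the graph norm. For such a form, the
Morrey--Kohn--H\"ormander formula \cite[Chapter~2]{Straube} states that
\begin{equation}\label{eq:MKH}
 Q(u)=\sideset{}{'}\sum_{|I|=q}\sum_{j=1}^n
 \left\|\frac{\partial u_I}{\partial\bar z_j}\right\|^2
 +\sideset{}{'}\sum_{|I|=q-1}\int_{\partial\Omega}
 \Lev\rho\bigl((u_{jI})_j\bigr)\frac{dS}{|\nabla\rho|}.
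\end{equation}
Here $z_n=w$, and the primes denote sums over increasing multiindices.
Each vector $(u_{jI})_j$ is complex tangential on $\partial\Omega$.
The boundary integrand is nonnegative and does not depend on the
defining function. On the part where $w\ne0$, use
$\log|w|^2+\varphi$ and the parametrization $w=R(z)e^{it}$. The measure
in \eqref{eq:MKH} becomes $\frac12R^2\,dt\,dv(z)$. By \eqref{eq:levi},
\[
 Q(u)\ge\|u_{\bar w}\|^2
 +c\int_{\Omega_0}\omega(L)R^2\int_0^{2\pi}|u(z,Re^{it})|^2\,dt\,dv(z).
\]
Apply \eqref{eq:disc} to every coefficient on every fiber. Multiply by
$\omega(L)$ and integrate over $\Omega_0$. Since
$\omega R^2\le\omega e^{-\omega}\le1$, we obtain \eqref{eq:fiber}.
\end{proof}

\subsection{Eigenvalue bounds and boundary discs}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Use the domain of Lemma~\ref{lem:domain}. Its section by $\{w=0\}$ is
$\Omega_0\times\{0\}$. Let $\Lambda\ge1$, and let
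$X\subset\operatorname{Dom}Q$ be a finite-dimensional space on which
$Q(u)\le\Lambda\|u\|^2$. Put
\[
 \kappa=\frac1{4C_0\Lambda},\qquad L_*=\psi(4C_0\Lambda).
\]
Let $u\in X$. Lemma~\ref{lem:fiber}, applied on all of $\Omega$, shows
that $\{L>L_*\}$ carries at most one quarter of $\|u\|^2$. The same lemma
shows that $\Omega^\kappa$ carries at most one quarter. Let $Z$ be the
complement of these two sets in $\Omega$.

At a point of $Z$ with $w\ne0$, we have
$\log|w|^{-2}\ge\varphi+\kappa$. Since $\psi'\ge1$, this gives
$G\le e^{-L-\kappa/b}$. The same bound is trivial when $w=0$. Therefore
\[
 -\rho\ge e^{-L}(1-e^{-\kappa/b})\ge c\kappa e^{-L_*}\ge ce^{-2L_*}=:d
 \quad\text{on }Z.
\]
The last inequality uses $1/\kappa\le L_*$. We may assume $c\le1$, so
that $\Lambda\le d^{-2}$. Choose $\chi\in C_c^\infty(\Omega)$ with
$0\le\chi\le1$, $\chi=1$ on $Z$, and $|\nabla\chi|\le C/d$. Then
$\|\chi u\|^2\ge\frac12\|u\|^2$. Integration by parts and \eqref{eq:MKH}
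give
\[
 \|\nabla(\chi u)\|^2
 =4\sum_j\left\|\frac{\partial(\chi u)}{\partial\bar z_j}\right\|^2
 \le CQ(u)+Cd^{-2}\|u\|^2\le Cd^{-2}\|\chi u\|^2.
\]
The map $u\mapsto\chi u$ is injective on $X$. Counting Dirichlet
eigenvalues on a fixed cube containing $\Omega$ now yields
\[
 \dim X\le Cd^{-2n}\le C\exp\bigl(4n\,\psi(4C_0\Lambda)\bigr).
\]
Take $\Lambda=\lambda_k^q+1$ and $\dim X=k$. For large $k$, concavity of
$\omega$ gives
\[
 \lambda_k^q+1\ge c\,\omega(c\log k)\ge c'\omega(\log k).
\]
Hence $\lambda_k^q\to\infty$, and $N_q$ is compact. By \eqref{eq:mu},
$\lambda_k^q\ge\mu_k$ for all large $k$.
\end{proof}

Property (P) requires, for each $M$, a smooth plurisubharmonic function
on $\overline\Omega$ with values in $[0,1]$ whose complex Hessian is at
least $M$ on $\partial\Omega$.

\begin{corollary}\label{cor:disc}
Let $n\ge3$ and $0<\mu_k=o(\log k)$. There is a bounded pseudoconvex
complete Hartogs domain $\Omega\subset\C^n$ with $C^\infty$ boundary
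such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\partial\Omega$ contains a complex manifold of dimension $n-2$,
and property \textup{(P)} fails;
\item $N_q$ is compact for $1\le q\le n-1$;
\item $\mu_k\le\lambda_k^q\le C\log k$ for $1\le q\le n-2$ and all large
$k$;
\item $c(\log k)^{-1/2}\le\max_js_k(H_{\bar z_j})\le\mu_k^{-1/2}$ for all
large $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $g$ be a smooth convex function on $\mathbb R$ that vanishes on
$(-\infty,1]$ and is positive on $(1,\infty)$. Put
\[
 \Omega_0=\{(z',z_{n-1})\in\C^{n-2}\times\C:
 g(|z'|^2)+|z_{n-1}|^2<1\}.
\]
This domain is smooth, bounded, and convex. Its boundary contains
$\{|z'|<1,\ z_{n-1}=1\}$. The domain of Theorem~\ref{thm:model} satisfies
$\partial\Omega_0\times\{0\}\subset\partial\Omega$. On a fixed boundary
disc, the maximum principle bounds the constant $M$ in property (P).
This proves (i). The other statements follow from
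Theorems~\ref{thm:variety} and~\ref{thm:model} and from \eqref{eq:HN}.
\end{proof}

Two finer questions remain. We do not claim that the constants $4$ and
$2$ in Theorems~\ref{thm:type} and~\ref{thm:hankel} are optimal.
Corollary~\ref{cor:disc} rules out every prescribed rate $o(\log k)$ in
Theorem~\ref{thm:variety}, but it does not decide whether a single smooth
domain with a boundary disc can satisfy $\lambda_k^1\ge c\log k$.

\end{document}
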